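\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lem}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newtheorem{ex}[te]{Example}
\theoremstyle{remark}
\newtheorem{rk}[te]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ns}[1]{{}^{*}#1}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cj}{\mathrm{c}}
\title{Elementary equivalence of virtually free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove André's conjecture that two finitely generated virtually free groups with the same $\forall\exists$-theory are elementarily equivalent. This classifies these groups up to elementary equivalence, shows that elementary equivalence between them is decidable, and determines their elementary subgroups. The proof is a back-and-forth argument in saturated models. It does not use quantifier elimination for free groups.
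\end{abstract}
\maketitle

\section{Introduction}

Tarski asked whether first-order logic can distinguish non-abelian free groups of different ranks. The answer came in two stages. Sacerdote \cite{Sac73}, building on work of Merzlyakov \cite{Mer66}, showed that $\forall\exists$-sentences cannot. More than thirty years later, Sela \cite{Sel06} and Kharlampovich--Myasnikov \cite{KM06} removed the restriction on quantifiers. Sela went on to treat torsion-free hyperbolic groups \cite{Sel09} and free products \cite{Sel10}.

For virtually free groups, which we always assume finitely generated, the first stage was carried out by André \cite{And19}. He classified them up to $\forall\exists$-equivalence and conjectured that this relation coincides with elementary equivalence \cite[Conjecture 1.25]{And19}. For free products of finite and free groups, the conjecture follows from \cite{Sel10}. André and Fruchter \cite{AF22} extended part of \cite{And19} to acylindrically hyperbolic groups, for formulas with at most three blocks of quantifiers. De la Nuez González \cite{dlN17} studied the related question of the positive theory of a free group with predicates for the cosets of a finite-index subgroup. Here we treat arbitrary sentences.

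\subsection*{Main result (see Theorem \ref{main})}
\emph{Two virtually free groups with the same $\forall\exists$-theory are elementarily equivalent.}

\medskip

André's classification uses two operations. We show that each of them preserves the full first-order theory.

\subsection*{Legal large extensions}

Call a finite subgroup $C$ of a virtually free group $G$ \emph{legal} if its normalizer $N_G(C)$ is not virtually cyclic and $C$ is the largest finite subgroup normalized by $N_G(C)$. The group $\Gamma=\langle G,t\mid [t,c]=1,\ c\in C\rangle$ is then a \emph{legal large extension} of $G$.

\begin{te}\label{large}
A virtually free group is an elementary subgroup of each of its legal large extensions.
\end{te}

For instance, $\mathrm{SL}_2(\Z)$ is an elementary subgroup of $\mathrm{SL}_2(\Z)\ast_{\Z/2\Z}(\Z/2\Z\times F_n)$. Theorem 1.10 of \cite{And19} concerns $\exists\forall\exists$-formulas only.

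\subsection*{Legal small extensions}

Let $K_G$ be the maximal order of a finite subgroup of $G$, and let $m=2K_G!$. If $N$ is infinite virtually cyclic and $K_N\leq K_G$, the $m$-th powers form an infinite cyclic normal subgroup $D(N)$ \cite[Section 6]{And19}. An embedding $N\to N'$ of such groups is \emph{nice} if it sends non-conjugate finite subgroups to non-conjugate subgroups and induces an injection $N/D(N)\to N'/D(N')$.

Suppose that $G$ has a one-edge splitting over a finite group $C$, and that $N=N_G(C)$ is virtually cyclic and not elliptic in this splitting. Given nice embeddings $N\to N'$ and $N'\to N$, the group $\Gamma=G\ast_N N'$ is a \emph{legal small extension} of $G$.

\begin{te}\label{small}
A virtually free group is elementarily equivalent to each of its legal small extensions.
\end{te}

\subsection*{Classification up to elementary equivalence}

A \emph{multiple legal extension} is the result of finitely many extensions of these two kinds.

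\begin{te}\label{main}
For finitely generated virtually free groups $G$ and $G'$, the following are equivalent.
\begin{enumerate}
\item $G$ and $G'$ are elementarily equivalent.
\item $G$ and $G'$ have the same $\forall\exists$-theory.
\item $G$ and $G'$ have isomorphic multiple legal extensions.
\end{enumerate}
\end{te}

The equivalence of (2) and (3) is \cite[Theorem 1.17]{And19}, which we do not reprove. The new implication is $(3)\Rightarrow(1)$.

\begin{co}\label{cor}
There is an algorithm which decides, from finite presentations, whether two virtually free groups are elementarily equivalent. Moreover, a subgroup $H$ of a virtually free group $G$ is an elementary subgroup if and only if $G$ is obtained from $H$ by finitely many legal large extensions.
\end{co}

\subsection{Outline of the proof}

We work in a saturated elementary extension $M$ of $G$. Lengths of elements of $M$ fall into orders of magnitude, or scales, and each infinite scale yields a real tree. Roughly speaking, a subgroup is \emph{tight} if, at every scale, it spans a subtree that shares no arc with its other translates. The main technical result (Theorem \ref{iso}) says that an isomorphism between tight subgroups which preserves lengths to first order preserves all formulas.

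Theorem \ref{iso} is proved by back-and-forth. Section \ref{sec:emb} extends a finite part of the isomorphism to a small elementary submodel, and Section \ref{sec:compl} enlarges this submodel to a tight subgroup.

The scales of a submodel are not well ordered, so one cannot argue by induction on them. By saturation, however, it suffices to control the geometry at finitely many scales. Between these scales we only keep track of Zariski-open conditions, using a density theorem (Proposition \ref{density}). This is enough because, for a suitable linear representation, non-conjugacy of non-commuting pairs is an open condition (Lemma \ref{flags}).

We use Rips theory and the shortening argument \cite{RS94,RW14}, but not the solution of Tarski's problem; for free groups we obtain another proof of it. Several ingredients adapt classical ideas: Merzlyakov's words \cite{Mer66}, as used in \cite{And19}, Baumslag's big powers \cite{Bau62}, Lyndon's extensions of centralizers \cite{Lyn60}, and the analysis of limit groups one scale at a time \cite{Gui04}.

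\section{Preliminaries}

\subsection{Saturated models and scales}

Until Section \ref{sec:end}, $G$ is a virtually free group which is not virtually cyclic. We fix a cocompact action of $G$, without inversions, on a simplicial tree $T$ with base vertex $o$. Edge stabilizers are finite, and vertex stabilizers are finite or virtually cyclic. We write $|g|=d(o,go)$, and $\|g\|$ for the translation length. Let $F$ be a free normal subgroup of finite index. A second group $G'$ comes with similar data, marked by primes. Let $K$ be a common multiple of $[G:F]$ and $[G':F']$.

Consider the many-sorted structure formed by $\Z$, $\R$ and the groups, trees and fields used below, with all possible relations. Fix a saturated elementary extension of large regular cardinality. (The theorems of the introduction are absolute, so we may assume the generalized continuum hypothesis.) The extension of an object $Y$ is written $\ns{Y}$, and we put $M=\ns{G}$ and $M'=\ns{G'}$.

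A set is \emph{internal} if it is definable with parameters, and \emph{small} if its cardinality is less than that of $M$. By saturation, a small, finitely satisfiable family of first-order conditions on a small set of unknowns has a solution. The word ``finite'' always has its standard meaning.

A \emph{model} is the subgroup $B\leq M$ underlying a small elementary substructure. The objects of this substructure are said to be \emph{defined over} $B$. A finite subset of $M$ defined over $B$ is contained in $B$.

For $x,y\geq 0$ in $\ns{\R}$, write $x\preceq y$ if $x\leq n(y+1)$ for some standard $n$, and $y\ll x$ otherwise. Write $x\asymp y$ if $x\preceq y\preceq x$; the classes of this relation are the \emph{scales}. Write $x\sim y$ if $x=y$, or if both are infinite and $x/y$ is infinitely close to $1$. For $H\leq M$, put
\[H_\lambda=\{h\in H:|h|\preceq\lambda\},\qquad H_{<\lambda}=\{h\in H:|h|\ll\lambda\}.\]
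The group $M_1$ of elements of finite length is the fundamental group of the graph of groups obtained from $T/G$ by replacing each vertex group $G_v$ by $\ns{G_v}$.

\subsection{Cones and lines}

Let $\E$ be the family of subgroups $\{h\in M:[g^K,hg^Kh^{-1}]=1\}$, where $g\in M$ has infinite order. In $G$, this formula defines the maximal virtually cyclic subgroup containing $g$. By transfer, members of $\E$ are self-normalizing, and distinct members have finite intersection.

For $E\in\E$ we have $E\cap\ns{F}=p^{\ns{\Z}}$. We call $p^{\pm1}$ the \emph{generator} of $E$, and $\|p\|$ its \emph{period}. Either $E$ is a vertex stabilizer, and we call it \emph{elliptic}, or it is the stabilizer of the axis of $p$, and we call it \emph{hyperbolic}.

Let $\lambda$ be infinite. The standard part of $d/\lambda$ is a pseudo-metric on $\{x\in\ns{T}:d(o,x)\preceq\lambda\}$. The associated metric space is a real tree $X_\lambda$. The group $M_\lambda$ acts transitively on it, and the stabilizer of $o$ is $M_{<\lambda}$. We put $X_\lambda(H)=H_\lambda\cdot o$.

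An \emph{arc} is a non-degenerate segment, and its \emph{stabilizer} is its pointwise stabilizer. Two sets \emph{overlap} if they share an arc. A \emph{line} of $X_\lambda$ is the non-empty image of the axis of a hyperbolic $E\in\E$ of period $\ll\lambda$. The lines of distinct groups do not overlap, since otherwise the commutator of the generators would fix an edge and be trivial. An arc is \emph{periodic} if it lies in a line, and \emph{piecewise periodic} if it is a finite union of periodic arcs.

A finite subgroup of $M_\mu$ is conjugate in $M_\mu$ to a subgroup of $G$. We call it legal if the latter is.

\begin{lem}\label{arcs}
The stabilizer of a periodic arc is an infinite subgroup of a member of $\E$. The stabilizer of a non-periodic arc is a legal finite group.
\end{lem}

\begin{proof}
An element of infinite order fixing an arc is hyperbolic in $\ns{T}$, because edge stabilizers are finite. Its translation length is $\ll\lambda$, and the arc lies on the corresponding line. This gives the first assertion. It also shows that the stabilizer $C$ of a non-periodic arc is a torsion group, hence finite.

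The group $C$ fixes a segment of $\ns{T}$ representing the arc. Conjugate $C$ into $G$. The group $N_G(C)$ acts cocompactly on the fixed tree of $C$. So the segment lies in the extension of a minimal $N_G(C)$-subtree, up to bounded end portions. As the arc is not periodic, $N_G(C)$ is not virtually cyclic. A finite group normalized by $N_G(C)$ fixes this subtree pointwise, so it lies in $C$.
\end{proof}

\begin{rk}\label{conjsize}
Let $u,v\in M_\lambda$ satisfy $[u^K,v^K]\neq1$. If $g$ conjugates both into $M_\lambda$, then $g\in M_\lambda$. Otherwise $u$ and $v$ would fix the arc $[o,g^{-1}o]$ of $X_{|g|}$.
\end{rk}

\begin{lem}\label{models}
Let $B$ be a model. Then $X_\lambda(B)$ is a subtree. An element of $M_\lambda$ sending a non-periodic arc of $X_\lambda(B)$ into $X_\lambda(B)$ belongs to $B$. A line overlapping $X_\lambda(B)$ is contained in it, and its generator belongs to $B$.
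\end{lem}

\begin{proof}
If $X_\lambda(B)$ is not a point, we may take $\lambda$ defined over $B$. For $b\in B$ and a real number $s\in[0,1]$, the vertex of $[o,bo]$ at distance $\lfloor s|b|\rfloor$ from $o$ is defined over $B$. It is therefore at finite distance from $B\cdot o$, which proves the first assertion.

Suppose that $g$ sends a non-periodic arc $[b_1o,b_2o]$ to $[b_3o,b_4o]$. Consider the elements of $M$ moving $b_1o,b_2o\in\ns{T}$ to within $\varepsilon\lambda$ of $b_3o,b_4o$. For every infinitesimal $\varepsilon$ there are at most $K$ of them. By overspill the same holds for some standard $\varepsilon>0$, so they all lie in $B$.

Likewise, if $[b_1o,b_2o]$ is periodic, then for some standard $\varepsilon>0$ exactly one $E\in\E$ of period at most $\varepsilon\lambda$ has an axis passing within $\varepsilon\lambda$ of both points. This $E$ is defined over $B$, and $E\cap B_\lambda$ is transitive on its line.
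\end{proof}

\begin{lem}\label{generic}
Let $C\leq M_{<\lambda}$ be legal and let $l>0$ be real. There is an element $z$ centralizing $C$, with $|z|\sim l\lambda$, such that $g[o,zo]$ overlaps $[o,zo]$ in $X_\lambda$ only if $g\in C$. One can also require that no translate of $[o,zo]$ overlaps any of finitely many given arcs.
\end{lem}

\begin{proof}
We may assume that $C\leq G$. Choose a hyperbolic element $a$ of the centralizer $Z_G(C)$ such that the pointwise stabilizer $C_a$ of its axis has minimal order. Let $g\in N_G(C)$. If $a$ and $gag^{-1}$ have distinct axes, then for large $j$ the axis of $a^jga^jg^{-1}$ contains long portions of both. Its stabilizer then lies in $C_a\cap gC_ag^{-1}$. So in all cases $g$ normalizes $C_a$, and legality gives $C_a=C$.

Choose $b\in Z_G(C)$ not preserving the axis of $a$. For a real $\beta\in(2/3,1)$, put $n=\lfloor\lambda^\beta\rfloor$, $r=\lfloor l\lambda/(n\|a\|)\rfloor$ and
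\[z=a^{n+r}b\,a^{n+2r}b\cdots a^{n+r^2}b.\]
Here $r$ is infinite and $r^2\ll n$, so $|z|\sim l\lambda$. Up to finite errors at the junctions, the segment $[o,zo]$ of $\ns{T}$ consists of $r$ runs along distinct translates of the axis of $a$. The lengths of any two runs differ by an infinite amount.

An overlap of $g[o,zo]$ with $[o,zo]$ in $X_\lambda$ contains infinitely many complete runs, and $g$ must send each of them to itself. So $g$ fixes a run pointwise, and $g\in C$.

Finally, two values of $\beta$ give arcs with no overlapping translates. Hence a given arc excludes only countably many values of $\beta$.
\end{proof}

\subsection{Actions on real trees}

Let $L\leq M_\lambda$ be finitely generated. It is virtually a limit group, so it is finitely presented and its abelian subgroups are finitely generated (see \cite{Gui04}). By Lemma \ref{arcs}, its arc stabilizers satisfy the ascending chain condition.

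A \emph{morphism} of real trees is a map such that every arc is a finite union of arcs on which it is isometric. We use Rips theory in the following form; see \cite{LP97}, \cite{BF95}, \cite[Proposition 7.2]{Gui98} and \cite[Proposition 1.25 and Appendix A]{Gui08}.

\begin{te}\label{rips}
Let $X\subset X_\lambda$ be an $L$-invariant subtree, $X_0\subset X$ a finite subtree, and $S\subset L$ a finite set. There are a geometric $L$-tree $R$, called a \emph{resolution}, an equivariant morphism $R\to X$, and an isometric lift of $X_0$ compatible with the partial action of $S$.

The tree $R$ is a finite graph of actions. Each of its non-degenerate vertex trees $Y$, called \emph{components}, has a finitely generated stabilizer $L_Y$ and is of one of the following types.
\begin{itemize}
\item \emph{Edge}: $Y$ is an arc fixed by $L_Y$, mapped isometrically to $X$, with no branch point in its interior.
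\item \emph{Axial}: $Y$ is isometric to $\R$ and $L_Y$ has dense orbits.
\item \emph{Surface}: modulo a finite kernel, the action is dual to an arational measured foliation on a compact conical hyperbolic $2$-orbifold.
\item \emph{Thin}: modulo a finite kernel, arc stabilizers are trivial, and the group has a free splitting with the same elliptic subgroups as $Y$.
\end{itemize}
Components other than edges are \emph{indecomposable}: given arcs $I,J\subset Y$, one can cover $J$ by a finite chain of $L_Y$-translates of $I$ in which consecutive terms overlap.
\end{te}

Indecomposability will be used as follows. Consider an $L_Y$-invariant family of pairwise non-overlapping subtrees of $X_\lambda$. If the image of $Y$ overlaps one of them, then it is contained in it. In particular, the image of an axial component lies in a line.

We need three more known results.

\begin{te}\label{tools}
Let $Y$ be a component of a resolution $R$.
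\begin{enumerate}
\item \cite[Theorems 4.8 and 4.15]{RW14} Suppose that $Y$ is axial or of surface type. Let $x\in R$ and let $S\subset L$ be finite. There is an automorphism $\sigma$ of $L$, which is a conjugation on each finite subgroup, with the following property for $s\in S$. If $[x,sx]$ overlaps a translate of $Y$, then $d(x,\sigma(s)x)<d(x,sx)$. Otherwise $\sigma(s)=s$.
\item \cite[Theorem 5.3]{Hor17} If $Y$ is thin, it is a limit of simplicial $L_Y$-trees with finite edge stabilizers and the same elliptic subgroups, each admitting an equivariant $1$-Lipschitz map to $Y$.
\item \cite[Theorem 1.2]{EGPS} If $Y$ is of surface type, it is a limit of trees dual to weighted two-sided simple closed curves, which are essential in the complement of the cone points and bound no Möbius band.
\end{enumerate}
\end{te}

Limits are taken in the equivariant Gromov--Hausdorff topology. Finitely many marked points of $Y$ can be approximated by points fixed by their stabilizers. In (2), the approximating points can be taken to map to the marked points: factor out the kernel, and attach an auxiliary free factor at each marked point with trivial stabilizer before applying the theorem.

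A \emph{surface subtree} of $X_\lambda$ is a subtree on which some subgroup of $M_\lambda$ has an action of surface type. By indecomposability, it contains no periodic arc.

\begin{lem}\label{surf}
The image of a surface component is a surface subtree. Two overlapping surface subtrees are equal. The global stabilizer of a surface subtree $Y$ in $M_\lambda$ has an action of surface type on $Y$, and contains with finite index every subgroup having such an action. For any arc $I\subset Y$, it is generated by the elements $g$ such that $gI$ overlaps $I$.
\end{lem}

\begin{proof}
A morphism from a tree of surface type to a tree with small arc stabilizers has no fold \cite{Sko96}. This gives the first assertion.

Let $Y_1,Y_2$ be overlapping surface subtrees, with groups $H_1,H_2$. Let $L$ be generated by $H_1$, $H_2$ and finitely many elements preserving $Y_1$. The actions on the $Y_i$ are geometric, so the $Y_i$ lift to a sufficiently fine resolution of $L$. We may assume that the lifts overlap, and that the lift of $Y_1$ overlaps its translates by the additional generators. By indecomposability, the lifts lie in a single component $Y$, and $L_Y=L$.

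The group $H_i$ is not virtually abelian, and it does not split over a finite group relative to its boundary subgroups. So $Y$ is of surface type. The boundary subgroups of $H_i$ fix points, hence lie in boundary subgroups of $L$. If $H_i$ had infinite index in $L$, it would split over a finite group relative to them. So the index is finite, and $Y_1=Y_2$ is the minimal subtree of $L$.

The index $[L:H_1]$ is bounded in terms of $K$ and the Euler characteristic of $H_1$. So we can take $L$ to be the full stabilizer. The last assertion follows from indecomposability.
\end{proof}

\section{A Zariski topology}

\subsection{Two representations}

Let $k=\mathbb{C}((\varpi))$, with valuation ring $\mathcal{O}$. \emph{Generic} complex parameters are algebraically independent over $\mathbb{Q}$.

\begin{lem}\label{scales}
There is a representation $\rho_0:F\to\mathrm{SL}_2(k)$ such that $g\in F$ is elliptic in $T$ if and only if $\mathrm{tr}\,\rho_0(g)=2$. Moreover, the translation lengths of the elements of an $r$-generated subgroup of $M$ lie in at most $4Kr$ infinite scales.
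\end{lem}

\begin{proof}
Choose a basis $\{z_i\}\cup\{x_j\}$ of $F$ such that the $\langle z_i\rangle$ represent the non-trivial vertex stabilizers. Send $z_i$ to $1+\varpi^{-1}J_i$, with $J_i$ a generic nilpotent matrix. Send $x_j$ to a generic conjugate of $\mathrm{diag}(\varpi^{-1},\varpi)$.

Let $g$ be hyperbolic and cyclically reduced, with $n$ syllables of the form $z_i^a$ or $x_j^{\pm1}$. The leading coefficients of the syllables are rank one matrices in general position. So $\mathrm{tr}\,\rho_0(g)$ has a pole of order exactly $n$, and $n$ agrees with $\|g\|$ up to a bounded factor.

If $L\leq M$ is $r$-generated, the entries of $\rho_0(L\cap\ns{F})$ generate a field of transcendence degree at most $4Kr$ over $\mathbb{Q}$. Elements whose valuations lie in distinct infinite scales are algebraically independent over $\mathbb{Q}$, because distinct monomials in them have distinct valuations.
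\end{proof}

\begin{lem}\label{flags}
There is a faithful representation $\rho_1:F\to\mathrm{GL}_6(k)$ with the following property. Let $(u_1,u_2)$ and $(v_1,v_2)$ be non-commuting pairs in $F$. If a non-zero matrix $h$ satisfies $h\rho_1(u_i)=\rho_1(v_i)h$ for $i=1,2$, then the two pairs are conjugate in $F$.
\end{lem}

\begin{proof}
\emph{Construction.} Fix a basis of $F$. To each letter $x$, inverses included, assign a generic complete flag $\Phi_x=(\Phi_x^1\subset\dots\subset\Phi_x^6)$ of $\mathbb{C}^6$. Let $\rho_1(x)$ act on $\Phi_x^i\cap\Phi_{x^{-1}}^{7-i}$ as $\varpi^{n_i}$, where $(n_i)=(-9,-5,-1,1,5,9)$.

Work in this eigenbasis. A flag of $k^6$ whose reduction is transverse to $\Phi_{x^{-1}}$ has the form $U\Phi_x$, with $U$ lower unitriangular over $\mathcal{O}$. Applying $\rho_1(x)$ multiplies the entry $U_{ab}$ by $\varpi^{n_a-n_b}$. So every infinite reduced word $\xi=x_1x_2\cdots$ defines a flag
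\[\Phi(\xi)=\lim_n\rho_1(x_1\cdots x_n)\Phi_{x_{n+1}},\]
which reduces to $\Phi_{x_1}$. The map $\xi\mapsto\Phi(\xi)$ is equivariant. If $w\neq1$ has attracting end $\xi$, then $\rho_1(w)$ contracts a neighbourhood of $\Phi(\xi)$. Hence its eigenvalues have distinct valuations, and $\Phi(\xi)$ is its attracting flag.

Suppose that $\xi$ and $\xi'$ have exactly $n\geq1$ initial letters in common. We claim that
\begin{equation}\label{rates}
\Phi^j(\xi)\equiv\Phi^j(\xi')\bmod\varpi^{4n}\quad(j\neq3),\qquad \Phi(\xi)\not\equiv\Phi(\xi')\bmod\varpi^{2n+1}.
\end{equation}
Indeed, the $j$-dimensional terms of $U\Phi_x$ and $U'\Phi_x$ agree to a given order if and only if the entries $(U^{-1}U')_{ab}$ with $b\leq j<a$ vanish to that order. The only entry which occurs for $j=3$ alone is the entry $(4,3)$. The action of $\rho_1(x)$ raises its valuation by exactly $2$, and raises the others by at least $4$. Before the last common letter is applied, this entry is a unit, by genericity. The claim follows by induction on $n$.

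\emph{Irreducibility.} Suppose that a non-cyclic subgroup of $F$ preserves a proper non-zero subspace, with reduction $V$. After conjugation, its minimal subtree in the Cayley tree branches at $1$, in directions $x,y,z$. Each pair of these directions is crossed by an axis. So $V$ is spanned by some of the lines $\Phi_x^i\cap\Phi_y^{7-i}$, and similarly for the pairs $(y,z)$ and $(x,z)$.

The first description shows that $V\supset\Phi_x^1$ or $V\subset\Phi_y^5$. By genericity, the second excludes the former and the third excludes the latter. So non-cyclic subgroups act irreducibly, and $h$ is invertible.

\emph{Rigidity.} Let $\xi_1,\xi_2,\xi_3$ be the attracting ends of $u_1,u_1^{-1},u_2$. Define $\xi_i'$ in the same way from $v_1,v_2$. Conjugating each pair, we may assume that both tripods have centre $1$. We have $h\Phi(\xi_i)=\Phi(\xi'_i)$.

For a generic triple of flags, the seven points
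\[\Phi_i^1,\qquad \Phi_i^2\cap\Phi_{i+1}^5\quad(i\in\Z/3\Z),\qquad \Phi_1^4\cap\Phi_2^4\cap\Phi_3^5\]
form a projective frame. (One example suffices: start from a frame, and choose general flags through the required points.) So, after scaling, $h\in\mathrm{GL}_6(\mathcal{O})$.

Distinct ordered triples of the generic flags $\Phi_x$ are projectively inequivalent, as their triple ratios show \cite{FG06}. Thus $\xi_i$ and $\xi'_i$ begin with the same letter. Let $n\geq1$ be the least length of a common prefix of $\xi_i$ and $\xi'_i$, for $i=1,2,3$, and suppose that $n$ is finite. The frame does not involve the three-dimensional terms, so $h$ is scalar modulo $\varpi^{4n}$ by \eqref{rates}. This contradicts the second half of \eqref{rates}. Hence $\xi_i=\xi'_i$ for all $i$, the matrix $h$ is scalar, and $u_i=v_i$.
\end{proof}

\subsection{Open conditions}

Embed $G$ in $\mathrm{GL}_d(k)$ by inducing $\rho_0\oplus\rho_1$. Give $M^n$ the topology induced by the Zariski topology over the field $\ns{k}$, using polynomials of standard degree. This topology is Noetherian. Closed sets are internal, word maps are continuous, and the cosets of $\ns{F}$ are closed.

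For pairs $\mathbf{u},\mathbf{v}\in M^2$ with $[u_1^K,u_2^K]\neq1$ and $[v_1^K,v_2^K]\neq1$, let $\cj(\mathbf{u},\mathbf{v})$ be the number of $h\in M$ such that $hu_i^Kh^{-1}=v_i^K$ for $i=1,2$. For other pairs, put $\cj(\mathbf{u},\mathbf{v})=\infty$.

\begin{de}
An \emph{open condition} is a condition of one of the forms
\[w\neq1,\qquad w\text{ is hyperbolic in }\ns{T},\qquad \cj((w_1,w_2),(w_3,w_4))\leq n,\]
where $w$ and the $w_i$ are words, possibly with coefficients, and $n\in\mathbb{N}$.
\end{de}

Open conditions define open sets. For the second form, apply Lemma \ref{scales} to $w^K$. For the third, each coset of $\ns{F}$ contains at most one conjugator. By Lemma \ref{flags}, the existence of one amounts to a linear system having a non-zero solution, which is a closed condition.

\begin{rk}\label{dense}
By transfer, the solutions in $G$ of a finite system of equations over $G$ are dense in its solutions in $M$. In particular, for $C\leq G$ finite and $z\in Z_M(C)$, the set $zZ_G(C)$ is dense in $Z_M(C)$. Similarly, for $u\in M$ and $n\in\ns{\Z}$, the set $u^{n+\Z}$ is dense in $u^{\ns{\Z}}$, because the closure of $u^\Z$ is an internal subgroup.
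\end{rk}

\subsection{Short solutions}

\begin{prop}\label{short}
Let $V\subset M^n$ be the solution set of a finite system of equations with coefficients in $M_\mu$. Then $V\cap M_\mu^n$ is dense in $V$.
\end{prop}

\begin{proof}
Let $V$ be a counterexample which is minimal for inclusion, and let $Z$ be the closure of $V\cap M_\mu^n$. Let $H$ be generated by $G$ and the coefficients. By minimality, an equation over $H$ satisfied by a point of $V\setminus Z$ holds on all of $V$. So $V$ is the set of homomorphisms from some finitely generated group $L\geq H$ to $M$ which are the identity on $H$, and those outside $Z$ are injective. The automorphisms of $L$ fixing $H$ pointwise preserve $Z$.

Take a maximal splitting of $L$ over finite groups relative to $H$, and let $U$ be the vertex group containing $H$. Automorphisms of $U$ which are conjugations on finite subgroups extend to $L$. Let $S$ be a finite generating set of $U$ containing generators of $H$. The set $V\setminus Z$ is internal, so it has a point $h$ minimizing $\lambda=\sum_{s\in S}|h(s)|$.

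Suppose that $\lambda\gg\mu$. Take a resolution for $U\simeq h(U)$ in which the segments $[o,so]$ lift. One of them overlaps a component $Y$. This component is neither thin nor an edge with finite stabilizer, since $U$ does not split over a finite group relative to $H$. If it is axial or of surface type, Theorem \ref{tools}(1) shortens $h$.

Suppose that $Y$ is an edge with infinite stabilizer. Let $\tau$ be the Dehn twist along $Y$ by a non-trivial element of $U_Y\cap\ns{F}$; such an element is central in $U_Y$. It acts on $\ns{T}$ as a translation of length $\ll\lambda$ along an axis whose line contains the image of $Y$. So, for a suitable $j\in\ns{\Z}$, precomposing with $\tau^j$ collapses the edges in the orbit of $Y$, and $h\tau^j$ is shorter than $h$. By internal induction on $j$, it lies outside $Z$.

Each case contradicts minimality, so $h(U)\subset M_\mu$. Now consider the homomorphisms $L\to M$ which agree with $h$ on $U$. They are given by homomorphisms of the other vertex groups and by edge elements. The group $U$ constrains these data only through finitely many finite groups, each conjugate into $G$ by an element of $M_\mu$. After absorbing these conjugators in the edge elements, we obtain a system of equations over $G$. Its solutions in $G$ are dense by Remark \ref{dense}, and they give points of $V\cap M_\mu^n$. Hence $h\in Z$, a contradiction.
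\end{proof}

\section{Tight subgroups}

\subsection{Isometries}

\begin{de}
A subgroup $A\leq M$ is \emph{tight} if it contains $M_1$ and the following hold for every infinite $\lambda$.
\begin{itemize}
\item[(T1)] $X_\lambda(A)$ is a subtree.
\item[(T2)] If $g\in M_\lambda$ and $gX_\lambda(A)$ overlaps $X_\lambda(A)$, then $g\in A$.
\item[(T3)] Every finite subset of $A_\lambda$ is conjugate in $A_\lambda$ either to a subset of $M_1$, or to a subset of some $A_\nu$ with no common fixed point in $X_\nu$.
\end{itemize}
An \emph{isometry} is an isomorphism $\phi:A\to A'$ between tight subgroups of $M$ and $M'$ such that $|\phi(a)|\sim|a|$ for all $a\in A$.
\end{de}

The group $M_1$ is tight. If $A$ is tight and $\lambda$ is infinite, then $A_{<\lambda}$ is tight. An isometry induces equivariant isometries $X_\lambda(A)\to X'_\lambda(A')$. These preserve periodicity of arcs, since arc stabilizers lie in $A$ and $A'$ by (T2).

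Our main technical result is the following. Its proof ends in Section \ref{sec:compl}.

\begin{te}\label{iso}
Let $\phi:A\to A'$ be an isometry. For every tuple $\mathbf{a}$ in $A$ and every formula $\theta$ in the language of groups, $M\models\theta(\mathbf{a})$ if and only if $M'\models\theta(\phi(\mathbf{a}))$.
\end{te}

\subsection{A density theorem}

\begin{lem}\label{amalgam}
If $A$ is tight, then $\langle A,M_\mu\rangle=A\ast_{A_\mu}M_\mu$.
\end{lem}

\begin{proof}
Otherwise there is a relation $a_1m_1\cdots a_nm_n=1$ with $a_i\in A\setminus M_\mu$ and $m_i\in M_\mu\setminus A$. Take $n$ minimal, and let $\lambda=\max|a_i|$. The relation defines a closed polygon in $X_\lambda$ whose sides lie in translates of $X_\lambda(A)$. Two sides overlap, so by (T2) the subword between them belongs to $A$. This gives a shorter relation.
\end{proof}

\begin{prop}\label{density}
Let $A$ be tight and let $\Pi=\langle A,M_\mu\rangle$. For every finite system of equations with coefficients in $\Pi$, the solutions in $\Pi$ are dense in the solutions in $M$.
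\end{prop}

\begin{proof}
A \emph{marked group} $\mathcal{L}$ consists of a finitely generated group $L$, finitely many finitely generated subgroups $H_j$, and homomorphisms $\eta_j$ from $H_j$ to $A$ or to $M_\mu$. A \emph{solution} is a homomorphism $h:L\to M$ together with elements $g_j\in M$ such that $h(x)=g_j\eta_j(x)g_j^{-1}$ for $x\in H_j$. A solution is \emph{bad} if it is not in the closure of the solutions with values in $\Pi$.

It suffices to show that there are no bad solutions. Indeed, write the coefficients of the given system as words in $A\cup M_\mu$. Let $H_1$ be generated by $G$ and the letters from $A$, and let $H_2$ be generated by $G$ and the letters from $M_\mu$. Let $L$ be generated by $H_1$, $H_2$ and a solution $\mathbf{x}$ of the system, and mark it by the inclusions. In any solution of this marked group, $g_1^{-1}g_2$ centralizes $G$, hence $M$. So $g_1^{-1}h(\mathbf{x})g_1$ solves the system.

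Suppose that $\mathcal{L}$ has a bad solution.

\emph{Step 1: the height.} Conjugate the $\eta_j$ by elements of $A$, using (T3). We may then assume that each $\eta_j(H_j)$ either lies in $M_\mu$, or lies in $A_{\nu_j}$ and fixes no point of $X_{\nu_j}$, for some $\nu_j\gg\mu$. This operation increases no scale.

By Proposition \ref{short}, the second case occurs. Call $\lambda=\max\nu_j$ the \emph{height} of $\mathcal{L}$. The image of any solution contains an element of translation length $\asymp\lambda$. By Proposition \ref{short} again, there is a bad solution with values in $M_\lambda$. Replace $L$ by its image. The solution remains bad, and $h$ is now the inclusion.

\emph{Step 2: a splitting.} Take a resolution of $L$ in which the segments $g_j[o,\eta_j(s)o]$ lift, for $s$ in a generating set of $H_j$. Subdivide the edges along the orbits of the lifts of the points $g_jo$. If $\nu_j\asymp\lambda$, the $H_j$-translates of the lifted segments form a subtree. Every component overlapping this subtree is mapped into $g_jX_\lambda(A)$. For an edge this holds because the edge is contained in the subtree. For the other types it follows from (T2) and indecomposability.

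Call \emph{black} a maximal connected union of components mapped into one translate of $X_\lambda(A)$. The black subtrees and the remaining components form a graph of actions. Take its skeleton, with the lifts of the points $g_jo$ and their translates among the vertices. Collapse the edges which are not incident to a black vertex. We get a bipartite $L$-tree, with black and white vertices, having the following properties.
\begin{itemize}
\item Each black vertex $v$ carries, equivariantly, a coset $g_vA_\lambda$, and $g_v^{-1}L_vg_v\leq A_\lambda$.
\item For each edge $e$ at $v$, the group $L_e$ fixes a point of $g_vX_\lambda(A)$. So $g_e^{-1}L_eg_e\leq A_{<\lambda}$ for some $g_e\in g_vA_\lambda$.
\item If $\nu_j\asymp\lambda$, then $H_j$ fixes a black vertex carrying $g_jA_\lambda$. Every other $H_j$ fixes a white vertex.
\end{itemize}
Since $L$ is finitely presented, we may replace this tree by a cocompact tree mapping to it, with the same properties and with finitely generated stabilizers.

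For each orbit of white vertices $w$, mark $L_w$ by the incident edge groups, with the maps $\mathrm{ad}(g_e^{-1})$, and by the $H_j$ assigned to that orbit. This gives marked groups $\mathcal{L}_w$ whose markings take values in $M_{<\lambda}$.

\emph{Step 3: gluing.} Suppose we are given a solution of each $\mathcal{L}_w$, with homomorphism $h_w$ and with conjugators $g'_e$ for the edge groups. Use $h_w$ on the white vertex groups and $\mathrm{ad}(g_v^{-1})$ on the black ones. On $L_e$, these maps differ by conjugation by $g'_e(g_e^{-1}g_v)$. So they define a homomorphism of $L$, which we may conjugate by an arbitrary $g\in M$.

The result is a solution of $\mathcal{L}$. Its coordinates are words in $g$ and the given solutions, with coefficients in $A$. Our bad solution arises in this way, and $G$ is dense in $M$. Hence some $\mathcal{L}_w$ has a bad solution, and its height is $\ll\lambda$. Moreover, the image of any solution of $\mathcal{L}_w$ is conjugate into the image of a solution of $\mathcal{L}$.

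\emph{Conclusion.} Iterating, we get marked groups $\mathcal{L}_0,\mathcal{L}_1,\dots$ of heights $\lambda_0\gg\lambda_1\gg\cdots$. Glue a solution of $\mathcal{L}_n$ back up to $\mathcal{L}_0$. This gives a homomorphism from the original group $L$ to $M$ whose image has translation lengths in all the scales $\lambda_0,\dots,\lambda_n$. For large $n$, this contradicts Lemma \ref{scales}.
\end{proof}

\begin{co}\label{isoopen}
Isometries preserve open conditions, and they preserve legality of finite subgroups.
\end{co}

\begin{proof}
Apply Proposition \ref{density} with $\mu=1$. A system of equations over $A$ with finitely many solutions has all of them in $A$. So $\cj$ is preserved.

By (T3), elliptic elements and finite subgroups of $A$ are conjugate in $A$ into $M_1$, where lengths are preserved exactly. An element $a$ is hyperbolic if and only if $|a^2|>|a|$. A finite subgroup of $M_1$ is legal if and only if its normalizer in $M_1$ is not virtually abelian and normalizes no larger finite subgroup of $M_1$.
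\end{proof}

\section{Embedding a model}\label{sec:emb}

\begin{de}
Let $B$ be a model. A homomorphism $f:B\to M'$ is \emph{faithful} if the following hold.
\begin{itemize}
\item[(F1)] $|f(b)|\sim|b|$ for all $b\in B$.
\item[(F2)] $f$ preserves open conditions. In particular, it is injective.
\item[(F3)] For every infinite $\lambda$, the induced isometry $X_\lambda(B)\to X'_\lambda(f(B))$ sends non-periodic arcs to non-periodic arcs. Every element of $M'_\lambda$ sending a non-periodic arc of $X'_\lambda(f(B))$ into $X'_\lambda(f(B))$ belongs to $f(B)$.
\end{itemize}
\end{de}

\begin{rk}\label{conseq}
We record two consequences.

(a) Let $\mathbf{u},\mathbf{v}$ be pairs in $B$ with $\cj(\mathbf{u},\mathbf{v})$ finite. All their conjugators lie in $B$. By (F2), all conjugators counted by $\cj(f(\mathbf{u}),f(\mathbf{v}))$ therefore lie in $f(B)$.

(b) Let $p\in B$ be the generator of a hyperbolic $E\in\E$, and let $E'\in\E'$ contain $f(p)$. Then $f(p)^K$ is a standard power of the generator of $E'$. To see this, conjugate in $B$ so that $|p|\asymp\|p\|=\nu$. The claim is clear if $\nu$ is finite. Otherwise the axis of $p$ in $X_\nu$ is not a line, so it contains a non-periodic arc. Then so does the axis of $f(p)$, and $E'$ has period $\asymp\nu$. This uses only the first half of (F3).
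\end{rk}

The aim of this section is the following result.

\begin{prop}\label{embed}
Let $\phi:A\to A'$ be an isometry. Every finite subset of $M$ lies in a model $B$ which admits a faithful homomorphism $f:B\to M'$ agreeing with $\phi$ on $A\cap B$.
\end{prop}

By the Löwenheim--Skolem theorem, we may choose $B$ to be elementary also in the language enlarged by predicates for $A$ and $\ll$. We fix such a model. Note that $X_\lambda(A\cap B)=X_\lambda(A)\cap X_\lambda(B)$.

\subsection{Reduction to one scale}

Let $b_1,b_2\in B$, with $\lambda=|b_1|\sim|b_2|$ infinite. Suppose that the middle third of $[o,b_1o]\subset X_\lambda$ is not piecewise periodic. For $x_1,x_2$ in $M$ or in $M'$, put
\[Q_\varepsilon(x_1,x_2)=\{g:\ |g|\leq\varepsilon\lambda,\ |x_2^{-1}gx_1|\leq\varepsilon\lambda\}.\]
As in Lemma \ref{models}, we can fix a standard $\varepsilon\in(0,1/10)$, depending on $b_1$ and $b_2$, such that $Q_{2\varepsilon}(b_1,b_2)$ is a finite subset of $B$. We impose on $f$ the first-order condition
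\begin{equation}\label{ov}
Q_\varepsilon(f(b_1),f(b_2))\subset f(Q_{2\varepsilon}(b_1,b_2)).
\end{equation}
The \emph{conditions at the scale of $\lambda$} are the conditions \eqref{ov} for all such pairs with $|b_1|\asymp\lambda$, together with $|f(b)|\sim|b|$ for $|b|\asymp\lambda$.

Let $B_0$ be $B_\mu$ or $B_{<\lambda}$. By Lemma \ref{amalgam}, a homomorphism $\psi:B_0\to M'$ agreeing with $\phi$ on $A\cap B_0$ extends by $\phi$ to $\langle A\cap B,B_0\rangle$. Call $\psi$ \emph{admissible} if this extension preserves open conditions, and if $\psi(B_0)$ lies in $M'_\mu$ or $M'_{<\lambda}$ respectively. By Corollary \ref{isoopen}, the restriction of $\phi$ to $B_1$ is admissible.

In the next two lemmas, $\mu$ and $\lambda$ are defined over $B$. In the first one, $\lambda$ may also exceed all scales of $B$.

\begin{lem}\label{between}
If $\mu\ll\lambda$, an admissible homomorphism $\psi$ on $B_\mu$ extends to an admissible homomorphism on $B_{<\lambda}$.
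\end{lem}

\begin{proof}
By saturation, it suffices to find an image for a finite tuple of $B_{<\lambda}$ subject to finitely many constraints. These are equations with coefficients in $\langle A\cap B_{<\lambda},B_\mu\rangle$, and open conditions with coefficients in $\langle A\cap B,B_\mu\rangle$. By Proposition \ref{density}, they are satisfied by a tuple of $\langle A_{<\lambda},M_\mu\rangle$. By elementarity, they are satisfied by a tuple of $\langle A\cap B_{<\lambda},B_\mu\rangle$. Take its image under the extension of $\psi$.
\end{proof}

\begin{lem}\label{onescale}
An admissible homomorphism $\psi$ on $B_{<\lambda}$ extends to an admissible homomorphism on $B_\lambda$ satisfying the conditions at the scale of $\lambda$.
\end{lem}

We first deduce the proposition.

\begin{proof}[Proof of Proposition \ref{embed}]
Given finitely many scales, apply the two lemmas alternately, starting from $B_1$. This gives a homomorphism on $B$ which extends $\phi|_{A\cap B}$, preserves open conditions, and satisfies the conditions at these scales. By saturation, some $f$ does so for all scales at once. It satisfies (F1) and (F2). We check (F3).

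Call an arc of $X_\lambda(B)$ \emph{wild} if it has a subarc whose middle third is not piecewise periodic. If an arc is not wild, each interior point has a piecewise periodic neighbourhood. Such an arc is either periodic or has a \emph{corner}, that is, an interior point where it passes from one line to another.

Let $I$ be wild. Translate the relevant subarc to the form $[o,b_1o]$. By \eqref{ov}, every element sending $f(I)$ into $X'_\lambda(f(B))$ lies in $f(B)$, and the stabilizer of $f(I)$ is finite. If instead $I$ has a corner, then so does $f(I)$, by (F2). This proves the first half of (F3).

It remains to consider an element $h$ sending $f(I)$ to $f(I_1)$, where $I$ is not periodic and neither arc is wild. Then $h$ sends the two lines at a corner of $f(I)$ to the two lines at a corner of $f(I_1)$. By Remark \ref{conseq}(b), it conjugates standard non-zero powers of the images of the first two generators to standard powers of the images of the other two. So $h\in f(B)$ by Remark \ref{conseq}(a).
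\end{proof}

\subsection{Proof of Lemma \ref{onescale}}

Put $P=B_{<\lambda}$ and $X=X_\lambda(B)$. Fix a finite set $S\subset B_\lambda$ and a standard $\delta>0$, and let $L=\langle S\rangle$. By saturation, it is enough to find a homomorphism $L\to M'_\lambda$ which
\begin{itemize}
\item agrees with $\psi$ on $S\cap P$ and with $\phi$ on $S\cap A$;
\item preserves open conditions with coefficients in $A\cap B$, these being mapped by $\phi$;
\item changes $d(o,so)$ by at most $\delta$ for $s\in S$;
\item satisfies finitely many given conditions \eqref{ov}.
\end{itemize}
For each of the latter, we assume that $S$ contains $b_1$, $b_2$, and the elements $g$ and $b_2^{-1}gb_1$ for $g\in Q_{2\varepsilon}(b_1,b_2)$. We also assume that $\delta\lambda\leq\varepsilon|b_1|$.

\medskip
\textbf{Step 1. A tree of pieces.} A \emph{piece} of $X$ is one of the following:
\begin{itemize}
\item a $B_\lambda$-translate of $X_\lambda(A\cap B)$, if this is not a point (an \emph{$A$-piece});
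\item a line or a surface subtree which lies in $X$ but in no $A$-piece.
\end{itemize}
By (T2) and Lemma \ref{surf}, a line or surface subtree overlapping $X_\lambda(A)$ has its global stabilizer in $A$ and lies in $X_\lambda(A)$. So distinct pieces do not overlap. By Lemmas \ref{models} and \ref{surf}, the global stabilizer of a surface subtree overlapping $X$ lies in $B$.

Take a resolution $R\to X$ of $L$ in which the segments $[o,so]$ lift, subdivided along the orbit of $o$. A component whose image lies in no piece is either a non-periodic edge or a thin component.

In both cases, the pointwise stabilizer in $M$ of the image is a legal finite subgroup of $B$. For an edge, this follows from Lemmas \ref{arcs} and \ref{models}. The image of such a thin component contains no periodic arc, by indecomposability. Take an arc in it whose stabilizer $C$ has maximal order. Within the image, the fixed sets of distinct conjugates of $C$ do not overlap. So $C$ fixes the whole image.

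Replace these thin components by simplicial trees, using Theorem \ref{tools}(2) with the attaching points and the base point marked. We get an $L$-tree $R_1$ with a $1$-Lipschitz map to $X$, in which each $d(o,so)$ has increased by at most $\delta$. Each component of $R_1$ either maps into a piece, or is an edge $e$ equipped with a legal group $C_e\geq L_e$ fixing its image. For each orbit of these edges, introduce abstract segments of the same length as $e$, indexed by $B_\lambda/C_e$. Call them \emph{bridges}.

Form a bipartite graph whose vertices are the points of $X$ on one side, and the pieces and bridges on the other. A piece is joined to each of its points. The bridge $gC_e$ is joined to the $g$-translates of the images of the two endpoints of $e$. The group $B_\lambda$ acts on this graph. Let $\Omega$ be the fundamental group of the quotient graph of groups, and let $\pi:\Omega\to B_\lambda$ be the natural map.

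Glue copies of the pieces and bridges according to the Bass--Serre tree of $\Omega$. This gives a real tree $W$ with an action of $\Omega$, and an equivariant $1$-Lipschitz map $\pi:W\to X$. The homomorphism $\pi$ is injective on the stabilizers of points and pieces. We identify the stabilizer of $o\in W$ with $P$, and that of the base $A$-piece with $A\cap B_\lambda$.

The skeleton of $R_1$ is a tree mapping to the bipartite graph, so this map lifts to the Bass--Serre tree. We obtain a homomorphism $\sigma:L\to\Omega$ with $\pi\sigma=\mathrm{id}$, and an equivariant $1$-Lipschitz map $R_1\to W$. Hence
\begin{equation}\label{lift}
d(o,so)\leq d(o,\sigma(s)o)\leq d(o,so)+\delta\qquad(s\in S).
\end{equation}
We have $\sigma(s)=s$ for $s\in S\cap P$. The same holds for $s\in S\cap A$, because every component overlapping the lift of $[o,so]$ is mapped into the base $A$-piece.

\medskip
\textbf{Step 2. Realizing the pieces.} We claim that there is a homomorphism $\chi:\Omega\to M'_\lambda$ with the following properties.
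\begin{enumerate}
\item[(i)] $\chi$ extends $\psi$ on $P$ and $\phi$ on $A\cap B_\lambda$.
\item[(ii)] For every tuple $\boldsymbol{\omega}$ in $\Omega$, an open condition over $A\cap B$ satisfied by $\pi(\boldsymbol{\omega})$ is satisfied by $\chi(\boldsymbol{\omega})$, the coefficients being mapped by $\phi$.
\item[(iii)] The map $\omega o\mapsto\chi(\omega)o$ extends to a map $J:W\to X'_\lambda$ which is isometric on each piece and each bridge.
\item[(iv)] Let $e$ be a bridge and $Y$ a piece or bridge. If $hJ(e)$ overlaps $J(Y)$ for some $h\in M'_\lambda$, then $h=\chi(\omega)$ for some $\omega$ with $\omega e=Y$.
\end{enumerate}

These properties amount to a small set of first-order conditions. For (iv), one requires for each standard $\eta>0$ that $J(e)$ has no self-overlap of length $\eta$ other than those given by its stabilizer. One also requires that no translate of $J(e)$ has an overlap of length $\eta$ with the image of a given arc of a piece, or of a bridge from another orbit. So it suffices to satisfy finitely many of these conditions, allowing a small error in (iii).

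Besides $P$ and $A\cap B_\lambda$, these finitely many conditions involve finitely many of the following objects:
\begin{itemize}
\item for a line piece through $o$, a finitely generated subgroup $D$ of its global stabilizer, containing its generator $p$;
\item for a surface piece $Y$ through $o$, its global stabilizer $H$, and elements $g_0=1,g_1,\dots,g_n$ corresponding to edges of the graph of groups, with $y_j=g_jo\in Y$;
\item for a bridge $[o,to]$ with stabilizer $C\leq P$, the stable letter $t$.
\end{itemize}
The relations are those of $D$ and $H$, and those identifying $D\cap P$, $g_j^{-1}H_{y_j}g_j$ and $t^{-1}Ct$ with subgroups of $P$. They form a finite system of equations over $P$, of which $\pi$ is a solution.

By Proposition \ref{short} and elementarity, this system has a solution in $P$ satisfying any prescribed finite set of open conditions satisfied by $\pi$. Composing with $\psi$ gives a solution $r$ in $M'_{<\lambda}$. It satisfies the corresponding open conditions, since $\psi$ is admissible. We now deform $r$.

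\emph{Lines.} For $d\in D$, let $x(d)\in\R$ be the signed position of $do$ on the line. Then $x(dd')=x(d)\pm x(d')$, according as $d$ centralizes or inverts $p$. The values of $x$ generate a finitely generated subgroup of $\R$. Taking coordinates in a basis, we write $x$ as a real combination of integer cocycles vanishing on $D\cap P$. Replace the real coefficients by suitable elements of $\ns{\Z}$. This gives a cocycle $n:D\to\ns{\Z}$ such that $n(d)\|\psi(p)\|/\lambda$ has standard part $x(d)$. Put $\chi(d)=\psi(p)^{n(d)}r(d)$.

\emph{Surfaces.} Before choosing $r$, approximate $(Y,y_0,\dots,y_n)$ by a simplicial tree $(Y',y'_0,\dots,y'_n)$ as in Theorem \ref{tools}(3). Subdivide so that the $y'_j$ are vertices. For each oriented edge $e$ of $Y'$, choose equivariantly a central element $\gamma_e$ of infinite order in $H_e$, with $\gamma_{\bar e}=\gamma_e^{-1}$. Make these choices coherently along subdivided edges. The $\gamma_e$ are hyperbolic, since they fix no point of $Y$.

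Let $e,e'$ be consecutive edges of a reduced path. If their common vertex is a subdivision point, or corresponds to a disc with two cone points of order two, then $\gamma_{e'}=\gamma_e$. In all other cases $[\gamma_e^K,\gamma_{e'}^K]\neq1$, because the curve bounds no Möbius band. We require $r$ to preserve these inequations, and the hyperbolicity of the $\gamma_e$, along the finitely many paths that matter.

Let $z_e=r(\gamma_e)^{n_e}$. Here $n_e\in\ns{\mathbb{N}}$ depends only on the orbit of the unoriented edge, and is chosen so that $\|z_e\|/\lambda$ is infinitely close to the length of $e$. Write $z[y,y']$ for the product of the $z_e$ along a segment $[y,y']$ of $Y'$, and put
\[\chi(s)=z[y'_0,sy'_0]\,r(s)\quad(s\in H),\qquad \chi(g_j)=z[y'_0,y'_j]\,r(g_j).\]
Since $z_{se}=r(s)z_er(s)^{-1}$, the relations hold. Moreover,
\[\chi(g_i^{-1}sg_j)=r(g_i)^{-1}\,z[y'_i,sy'_j]\,r(sg_j).\]
Each $z_e$ translates along a line of $X'_\lambda$ through $o$. Two consecutive factors have distinct lines, or translate in the same direction. So there is no backtracking, and this element moves $o$ by $d(y'_i,sy'_j)$. This gives (iii) up to the error of the approximation.

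\emph{Bridges.} The group $C$ is conjugate in $P$ into $G$, so $\psi(C)$ is legal by Corollary \ref{isoopen}. Put $\chi(t)=z\,r(t)$, where $z$ is given by Lemma \ref{generic} and $[o,zo]$ has the length of the bridge. Choose these elements one after another, avoiding the previous ones and the finitely many relevant arcs of $A$-pieces. The arcs just constructed for lines and surfaces are piecewise periodic. They are avoided automatically, since $[o,zo]$ contains no periodic arc.

\emph{Open conditions.} The prescribed open conditions hold when all the exponents are $0$ and all the elements $z$ are trivial. By Remark \ref{dense}, we can make them hold for $\chi$. To do so, change the exponents by standard integers, and multiply each $z$ on the right by an element of $M'_{<\lambda}$ centralizing $\psi(C)$. This affects none of the properties above, and the claim is proved.

\medskip
\textbf{Step 3. Overlaps.} Let $Y_1,Y_2$ be pieces or bridges of $W$, and let $h\in M'_\lambda$. We show:
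\begin{itemize}
\item[$(\ast)$] if $hJ(Y_1)$ and $J(Y_2)$ share a non-periodic arc, then $h=\chi(\omega)$ for some $\omega\in\Omega$ with $\omega Y_1=Y_2$.
\end{itemize}
Neither $Y_i$ is a line, and (iv) covers bridges. Three cases remain.

\emph{Two $A$-pieces.} We may assume that both are the base $A$-piece. Then $h\in A'$ by (T2). The element $\phi^{-1}(h)$ sends a non-periodic arc of $X$ into $X$, so it lies in $A\cap B_\lambda$ by Lemma \ref{models}.

\emph{Two surface pieces}, with global stabilizers $H_1,H_2\leq\Omega$. By (ii), $\chi$ is injective on each $H_i$, so $J(Y_i)$ is a surface subtree. By Lemma \ref{surf}, the groups $h\chi(H_1)h^{-1}$ and $\chi(H_2)$ are commensurable. Choose pairs $\mathbf{u}$ in $H_1$ and $\mathbf{v}$ in $H_2$, with non-commuting $K$-th powers, such that $h\chi(\mathbf{u})h^{-1}=\chi(\mathbf{v})$.

Let $g$ be a conjugator counted by $\cj(\pi(\mathbf{u}),\pi(\mathbf{v}))$. It lies in $B_\lambda$, by Remark \ref{conjsize}. It sends an axis in $\pi(Y_1)$ to an axis in $\pi(Y_2)$, so $g\pi(Y_1)=\pi(Y_2)$. Therefore $g$ lifts to an element $\omega\in\Omega$ with $\omega Y_1=Y_2$, and $\omega$ conjugates $u_i^K$ to $v_i^K$. By (ii), the elements $\chi(\omega)$ obtained in this way are distinct, and $\cj(\chi(\mathbf{u}),\chi(\mathbf{v}))\leq\cj(\pi(\mathbf{u}),\pi(\mathbf{v}))$. So $h$ is one of them.

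\emph{A surface piece $Y_1$ and the base $A$-piece.} The surface subtree $hJ(Y_1)$ lies in $X'_\lambda(A')$, and its global stabilizer lies in $A'$. Its preimage under $\phi$ is a surface subtree overlapping $X$, whose global stabilizer lies in $A\cap B$. So a pair $\mathbf{u}$ in $H_1$ with non-commuting $K$-th powers satisfies $h\chi(\mathbf{u})h^{-1}=\phi(\mathbf{v})$, for some pair $\mathbf{v}$ in $A\cap B_\lambda$. By (ii), $\cj(\pi(\mathbf{u}),\mathbf{v})>0$. Then $\pi(Y_1)$ overlaps an $A$-piece, which is impossible. This proves $(\ast)$.

Note also that a periodic arc in $J(Y)$ comes from a line contained in $Y$. In that case $Y$ is a line piece or an $A$-piece.

We deduce that $J$ is an isometric embedding. Otherwise, after a translation, two distinct pieces or bridges $Y_1,Y_2$ through $o$ have images sharing an arc $I$ which starts at $o$.

If $I$ is not periodic, $(\ast)$ gives $\omega$ with $\chi(\omega)=1$ and $\omega Y_1=Y_2$. Since $J$ is injective on $Y_2$, we get $\omega o=o$. So $\omega\in P$ and $\omega=1$, a contradiction.

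If $I$ is periodic, each $Y_i$ contains a line through $o$, with generator $p_i\in P$, such that $\psi(p_i)$ fixes $I$. Then $\psi(p_1)^K$ and $\psi(p_2)^K$ commute, hence so do $p_1^K$ and $p_2^K$. The two lines coincide in $X$, so $\pi(Y_1)=\pi(Y_2)$. As both pieces contain $o$, we get $Y_1=Y_2$, again a contradiction.

\medskip
\textbf{Step 4. Conclusion.} Consider $\chi\sigma:L\to M'_\lambda$. It meets the first three requirements, by (i), (ii), \eqref{lift} and Step 3. We check \eqref{ov}, rescaling so that $d(o,b_1o)=1$.

Let $h\in Q_\varepsilon(\chi\sigma(b_1),\chi\sigma(b_2))$. Let $I$ be the segment $[o,\sigma(b_1)o]\subset W$, with a portion of length $\varepsilon$ removed at each end. Then $hJ(I)\subset J(W)$. The set $\pi(I)$ contains the middle third of $[o,b_1o]$, so $I$ is not covered by finitely many lines.

Cut $I$ into finitely many arcs, so that each of them and its image under $J^{-1}hJ$ lie in single pieces or bridges. One of these arcs has a non-periodic image under $J$. By $(\ast)$, $h=\chi(\omega)$ for some $\omega\in\Omega$.

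Since $J$ is isometric and $\pi$ is $1$-Lipschitz, $g=\pi(\omega)$ belongs to $Q_{2\varepsilon}(b_1,b_2)$. The element $\kappa=\sigma(g)^{-1}\omega$ lies in $\ker\pi$. By \eqref{lift}, it moves both $o$ and $\sigma(b_1)o$ by at most $4\varepsilon$.

Suppose that $\kappa\neq1$. Then it is hyperbolic in $W$, since $\pi$ is injective on point stabilizers. Both points lie within $2\varepsilon$ of its axis, and $\pi$ maps this axis to a set of diameter at most $4\varepsilon$. This gives $1\leq8\varepsilon$, which is false. Hence $h=\chi\sigma(g)$, as required. \qed

\section{Proof of Theorem \ref{iso}}\label{sec:compl}

\subsection{Extending exponents}

\begin{lem}\label{expo}
Let $\Lambda\leq\ns{\Z}$ be a small pure subgroup containing $1$. Let $\theta:\Lambda\to\ns{\Z}$ be additive, with $\theta(1)=1$ and $|\theta(n)|\sim|n|$. Then $\theta$ extends to an automorphism of $\ns{\Z}$ with the same properties.
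\end{lem}

\begin{proof}
The map $\theta$ preserves residues modulo standard integers, so its image is pure. By back-and-forth, it suffices to extend $\theta$ to the pure closure of $\Lambda+\Z n$, for $n\notin\Lambda$. We need an element $n'$ with the same residues as $n$, such that $|n'-\theta(v)|\sim|n-v|$ for all $v\in\mathbb{Q}\Lambda$. All the numbers $|n-v|$ are infinite.

By saturation we may consider finitely many $v$ and one modulus. Let $v_0$ be the closest to $n$ among these $v$. On the elements of $\mathbb{Q}\Lambda$ in the scale of $|n-v_0|$, the ratio $\theta(x)/x$ is infinitely close to a constant sign $s$, by additivity. If there are no such elements, put $s=1$. Take $n'$ at finite distance from $\theta(v_0)+s(n-v_0)$, with the required residue. This works because $|n-v|\geq|n-v_0|$ for each $v$.
\end{proof}

\subsection{From models to tight subgroups}

\begin{prop}\label{complete}
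Let $f:B\to M'$ be faithful, and suppose that it agrees on $B_1$ with an isometry $\alpha:M_1\to M'_1$. Then $f$ extends to an isometry between tight subgroups.
\end{prop}

\begin{proof}
Put $D=f(B)$. Let $(E_i)$ represent the $B$-conjugacy classes of members of $\E$ defined over $B$. By elementarity, they are pairwise non-conjugate in $M$. Choose them so that the generator $p_i$ satisfies $|p_i|\asymp\nu_i$, where $\nu_i$ is the period. Let $E'_i\in\E'$ contain $f(p_i)$; then $D\cap E'_i=f(B\cap E_i)$. We show that $f$ extends to an isometry from
\[\overline{B}=\langle B,(E_i)\rangle\qquad\text{to}\qquad\overline{D}=\langle D,(E'_i)\rangle.\]
These groups contain $M_1$ and $M'_1$.

\emph{Step 1: the groups $E_i$.} The $E'_i$ are pairwise non-conjugate. Indeed, if $E'_i$ and $E'_j$ are conjugate, then $\nu_i\asymp\nu_j$ by Remark \ref{conseq}(b), and there is a conjugator in $M'_{\nu_i}$. It lies in $D$ by (F3) if $\nu_i$ is infinite, and in $\alpha(M_1)$ otherwise. Hence $i=j$.

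We extend $f|_{B\cap E_i}$ to an isomorphism $E_i\to E'_i$ preserving lengths up to $\sim$. If $E_i$ is elliptic, use $\alpha$.

If $E_i$ is hyperbolic, then $(E_i)_{\nu_i}\subset B$. The map $f$ sends this group onto $(E'_i)_{\nu_i}$, again by (F3) or by means of $\alpha$. Put $u_i=p_i^K$. The normal subgroups $u_i^{\ns{\Z}}\leq E_i$ and $f(u_i)^{\ns{\Z}}\leq E'_i$ have finite index, and $E_i=(E_i)_{\nu_i}u_i^{\ns{\Z}}$. For $n$ defined over $B$, Euclidean division by the second index shows that $f(u_i^n)=f(u_i)^{\theta(n)}$ for some $\theta(n)\in\ns{\Z}$. Lemma \ref{expo}, applied to $\theta$, gives the extension.

\emph{Step 2: normal forms.} Let $\widetilde{B}$ be the amalgam of $B$ with the $E_i$ over the groups $B\cap E_i$. By Step 1, we have an epimorphism $\tilde f:\widetilde{B}\to\overline{D}$.

Consider the graph $\mathcal{G}$ whose vertices are the cosets $gD$ and the conjugates of the $E'_i$ in $M'$. Join $gD$ to $E$ when $E\cap gDg^{-1}$ is infinite. By Step 1, the Bass--Serre tree of $\widetilde{B}$ maps to $\mathcal{G}$ in a locally injective way.

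The graph $\mathcal{G}$ has no cycle of length $4$. Indeed, suppose that $D$ and $gD$ are both adjacent to $dE'_id^{-1}$, with $d\in D$. Then $g\in dE'_iD$, so $g^{-1}$ conjugates $df(u_i)d^{-1}$ into $D$. If this happens for two distinct neighbours, then $g\in D$ by Remark \ref{conseq}(a).

Write an element of $\widetilde{B}$ as a reduced word $w=b_0e_1b_1\cdots e_nb_n$, with $b_j\in B$ and $e_j\in E_{i_j}\setminus B$. By elementarity, we may assume that each $b_j$ is shortest in $E_{i_j}b_jE_{i_{j+1}}$; at the two ends we use one-sided cosets. Call such a word \emph{normal}. We use the same term for cyclic words.

Let $\lambda$ be the largest length of a syllable, and suppose that it is infinite. If $E_{i_j}$ is hyperbolic, then $\nu_{i_j}\ll|e_j|\leq\lambda$, because $e_j\notin B$. The word $\tilde f(w)$ defines a broken path in $X'_\lambda$ and a path in $\mathcal{G}$. Each side of the former belongs to a vertex of the latter. By normality, a side coming from $b_j$ does not overlap the lines of the neighbouring vertices.

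Suppose that the path in $\mathcal{G}$ is a geodesic or a shortest cycle. We claim that no two sides overlap. By (F3), a non-periodic overlap would make two coset vertices equal. Consider a periodic overlap, on the line of $E$. By (F3) and Lemma \ref{models}, each of the two vertices is equal or adjacent to $E$. If one equals $E$, the two are neighbours on the path. If both are adjacent to $E$, they are at distance two on the path, and $E$ is the vertex between them, since there is no cycle of length $4$. Both cases contradict normality.

It follows that a shortest cycle in $\mathcal{G}$ would have all its syllables in $M_1$. As $\tilde f$ agrees with $\alpha$ on these syllables, we would have $w=1$ in $M$, with all $E_{i_j}$ elliptic. Each $b_j$ then gives a non-trivial segment between the vertices fixed by the adjacent groups, whose first and last edges are defined over $B$. No $e_j$ sends an edge defined over $B$ to another such edge, because edge stabilizers are finite and $e_j\notin B$. So we would get a closed path in $\ns{T}$ without backtracking.

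Hence $\mathcal{G}$ is a forest, and $\tilde f$ is injective. For a normal word with $\lambda$ infinite, the claim gives
\begin{equation}\label{nf}
|\tilde f(w)|\sim\sum|b_j|+\sum|e_j|.
\end{equation}
All of this applies also to the inclusion $B\to M$, which is faithful by Lemma \ref{models}. Thus $\widetilde{B}=\overline{B}$, and $\tilde f:\overline{B}\to\overline{D}$ is an isomorphism preserving lengths up to $\sim$.

\emph{Step 3: (T1) and (T2).} By Step 2, a segment $[o,wo]$ with $w\in\overline{D}_\lambda$ is a finite union of sides. Each side lies in a $\overline{D}_\lambda$-translate of $X'_\lambda(D)$ or of the line of some $E'_i$. This gives (T1).

If $gX'_\lambda(\overline{D})$ overlaps $X'_\lambda(\overline{D})$, then $g$ sends an arc of one side into another. If this arc is not periodic, then $g\in\overline{D}$ by (F3). If it is periodic, then $g\in\overline{D}E'_i\overline{D}=\overline{D}$ for some $i$, by Step 1. This gives (T2). The same arguments apply to $\overline{B}$.

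\emph{Step 4: (T3).} It suffices to treat $\overline{B}$. Let $v_0$ be the vertex of its Bass--Serre tree fixed by $B$. By \eqref{nf}, the prefixes of a normal word for an element $w\in\overline{B}_\nu$ lie in $\overline{B}_\nu$. So all translates of $v_0$ on $[v_0,wv_0]$ lie in $\overline{B}_\nu v_0$. Let $S\subset\overline{B}_\lambda$ be finite.

Suppose that $S$ fixes a vertex. Conjugating by a prefix, we may assume that $S\subset B$ or $S\subset E_i$. In the first case, conjugate by an element of $B_\lambda$ minimizing the total length; the result satisfies (T3). If $E_i$ is elliptic, then $S\subset M_1$. If $E_i$ is hyperbolic and $S\not\subset B$, conjugate within $(E_i)_\lambda$ so that one reflection of $S$, if there is any, has length $\preceq\nu_i$. Then either $S\subset B$, or $\langle S\rangle$ contains a translation whose length is comparable to $\max_{s\in S}|s|$.

Suppose now that $S$ fixes no vertex. After a conjugation in $\overline{B}_\lambda$, some $s\in\langle S\rangle$ has an axis through $v_0$. Let $p,p'\in B$ be the generators attached to the two neighbours of $v_0$ on this axis. The normal form of $s$ shows that $|p|,|p'|\preceq|s|$. Conjugate in $B_\lambda$ so that $|p|+|p'|$ is minimal.

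We claim that the scale of $S$ is now minimal in its $\overline{B}$-conjugacy class. By (T1), this implies (T3). Suppose that $aSa^{-1}\subset\overline{B}_\nu$. The vertex $av_0$ lies on the axis of $asa^{-1}$, so $a\in\overline{B}_\nu b$ for some $b\in B$. Then $bSb^{-1}\subset\overline{B}_\nu$, so $b$ conjugates $p$ and $p'$ into $B_\nu$. By minimality, $p,p'\in B_\nu$. By Remark \ref{conjsize}, $b\in B_\nu$. Hence $S\subset\overline{B}_\nu$.
\end{proof}

\subsection{The back-and-forth}

\begin{proof}[Proof of Theorem \ref{iso}]
We argue by induction on $\theta$, for all isometries at once and in both directions. Only the existential quantifier needs attention. Suppose that $M\models\theta(\mathbf{a},c)$, with $\mathbf{a}$ in $A$ and $c\in M$.

Proposition \ref{embed} gives a faithful homomorphism defined on a model containing $\mathbf{a}$ and $c$, which agrees with $\phi$ on $\mathbf{a}$ and on the elements of finite length. Proposition \ref{complete}, with $\alpha=\phi|_{M_1}$, extends it to an isometry $\phi_1$. By the induction hypothesis, $M'\models\theta(\phi(\mathbf{a}),\phi_1(c))$. For the converse, apply the same argument to $\phi^{-1}$.
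\end{proof}

\section{Proof of Theorems \ref{large}, \ref{small} and \ref{main}}\label{sec:end}

\subsection{Legal large extensions}

\begin{proof}[Proof of Theorem \ref{large}]
Let $\Gamma=\langle G,t\mid[t,C]=1\rangle$. Split $G$ as a finite graph of finite groups, and add a loop for $t$. We apply the previous sections to $\Gamma$ and the resulting tree. Thus $M=\ns{\Gamma}$ and $M_1=\Gamma$.

Fix an infinite $\lambda$, and let $\tau$ be the element $z$ constructed in Lemma \ref{generic}, with $l=1$. Since $C$ is legal in $G$, the elements $a$ and $b$ of that construction can be chosen in $Z_G(C)$. So $\tau\in\ns{Z_G(C)}$. For each real $s\in(0,1)$, choose an initial subproduct $\tau_s$ of $\tau$ with $|\tau_s|\sim s\lambda$. Put $\tau_0=1$ and $\tau_1=\tau$. Let $A$ be generated by $\Gamma$ and the $\tau_s$. It is a quotient of
\[\widetilde{A}=\langle\Gamma,(\tau_s)_{0<s\leq1}\mid[\tau_s,C]=1\rangle.\]

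Write an element of $\widetilde{A}\setminus\Gamma$ as
\[w=\gamma_0(\tau_{s_1}^{-1}\tau_{s'_1})\gamma_1\cdots(\tau_{s_n}^{-1}\tau_{s'_n})\gamma_n,\]
with $\gamma_i\in\Gamma$ and $n$ minimal. This word defines a broken path in $X_\lambda$ whose sides lie in translates of $[o,\tau o]$. If two consecutive sides overlap, then $\tau_{s'_i}\gamma_i\tau_{s_{i+1}}^{-1}\in C$. So $s'_i=s_{i+1}$ and $\gamma_i\in C$, contradicting minimality. Therefore
\[|w|\sim\lambda\sum|s_i-s'_i|.\]

It follows that $A=\widetilde{A}$, that $A_{<\lambda}=\Gamma$, and that $X_\lambda(A)=A\cdot[o,\tau o]$ is a subtree. Property (T2) follows from Lemma \ref{generic}. Property (T3) holds because point stabilizers in $X_\lambda(A)$ are conjugates of $\Gamma$. So $A$ is tight.

The automorphism of $A$ which fixes $\Gamma$ and the $\tau_s$ with $s<1$, and sends $\tau$ to $\tau t$, is an isometry. By Theorem \ref{iso}, $\tau$ and $\tau t$ satisfy the same formulas over $\Gamma$.

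We apply the Tarski--Vaught test. Suppose that $\Gamma\models\theta(w(t))$, where the formula $\theta$ and the word $w$ have parameters in $G$. For every $x\in Z_G(C)$, the map $t\mapsto xt$ is an automorphism of $\Gamma$ fixing $G$, so $\Gamma\models\theta(w(xt))$. By transfer, $M\models\theta(w(\tau t))$, hence $M\models\theta(w(\tau))$. Since $\tau\in\ns{G}$, transfer gives $x\in G$ with $\Gamma\models\theta(w(x))$. The witness $w(x)$ lies in $G$.
\end{proof}

\subsection{Legal small extensions}

\begin{proof}[Proof of Theorem \ref{small}]
Let $\Gamma=G\ast_NN'$, and regard $N$ as a subgroup of $N'$. We first construct an isomorphism $\beta:\ns{N}\to\ns{N'}$ which is a conjugation on each finite subgroup of $N$.

Each of $N$ and $N'$ embeds in the other. So they have the same maximal finite normal subgroup $C$, and the quotients by $C$ are both cyclic or both dihedral \cite[Section 6]{And19}. Let $N'$ act on $\R$ by maps $y\mapsto\pm y+n$, with $n\in\Z$ and with kernel $C$, so that some $z\in N'$ acts as $y\mapsto y+1$. In the dihedral case, choose the origin to be fixed by a reflection of $N$. Put $\delta(x)=x\cdot0$. Then $\delta(N)=\ell\Z$ for some $\ell\geq1$.

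The nice embeddings show that $N/D(N)\to N'/D(N')$ is bijective. Since $D(N')=\langle z^m\rangle$, the integer $\ell$ is prime to $m$, hence to $2m$. As in \cite{And19}, we use Dirichlet's theorem: there is an infinite prime $p\equiv\ell\bmod 2m$. By quantifier elimination for abelian groups, $p$ has the same type as $1$ in the saturated group $(\ns{\Z},+)$. So some automorphism $\theta$ of this group sends $1$ to $p$. It satisfies $\theta(n)\equiv\ell n\bmod 2m$ for all $n$. Define
\[\beta(x)=z^{\theta(\delta(x)/\ell)-\delta(x)}\,x\qquad(x\in\ns{N}).\]
The exponent is a cocycle with values in $2m\ns{\Z}$, so $\beta$ is a homomorphism. It is the identity on $C$, and $\delta(\beta(x))=\theta(\delta(x)/\ell)$, so it is bijective. If $x$ is a reflection with exponent $2mj$, then $\beta$ is the conjugation by $z^{mj}$ on $\langle C,x\rangle$.

If $G$ is virtually cyclic, then $G=N$ and $\Gamma=N'$, and we are done.

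Otherwise, consider the Bass--Serre tree of the splitting of $G$ over $C$. The translates of the axis of $N$ cover it, and two distinct translates share no edge. Replace each of them by the cone on its vertices. Then refine the other vertex groups into graphs of finite groups. This gives a splitting of $G$ with finite edge groups, in which one vertex group is $N$ and the others are finite. Replacing $N$ by $N'$ gives a splitting of $\Gamma$.

Use these splittings to define lengths on $M=\ns{G}$ and $M'=\ns{\Gamma}$. The isomorphism $\beta$ is a conjugation on each edge group. So it extends to an isomorphism $M_1\to M'_1$, induced by an isomorphism of pointed Bass--Serre trees. This is an isometry between tight subgroups. By Theorem \ref{iso}, $M$ and $M'$ satisfy the same sentences in the language of groups, hence so do $G$ and $\Gamma$.
\end{proof}

\subsection{Classification and algorithm}

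\begin{proof}[Proof of Theorem \ref{main}]
The implication $(1)\Rightarrow(2)$ is trivial, and $(2)\Rightarrow(3)$ is \cite[Theorem 1.17]{And19}. Legal extensions of virtually free groups are virtually free. So $(3)\Rightarrow(1)$ follows by applying Theorems \ref{large} and \ref{small} repeatedly.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite[Theorem 9.1]{And19}, one can decide whether two virtually free groups have the same $\forall\exists$-theory. By Theorem \ref{main}, the same algorithm decides elementary equivalence.

If $H$ is an elementary subgroup of $G$, then $G$ is obtained from $H$ by finitely many legal large extensions, by the main theorem of \cite{And21}. The converse follows from Theorem \ref{large}.
\end{proof}

\end{document}
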